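\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\bigskip\noindent{\em Proof.}\ }
\title{On the Chern Classes of Rank Two\\ Vector Bundles on $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $c_1,c_2$ be any integers with $c_1^2<4c_2$. We show that for some $m>0$
there is a stable rank two vector bundle on $\PP^4$ with Chern classes
$(mc_1,m^2c_2)$. The ground field may be ${\mathbb C}$, or any algebraically
closed field of characteristic $\ne 2$.

It follows that every topological rank two bundle of negative discriminant on
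complex projective $4$-space becomes algebraic after pullback by a finite map,
and that every imaginary quadratic field is generated by the Chern roots of a
stable rank two bundle. The Horrocks--Mumford bundle and its pullbacks account
for the single field ${\mathbb Q}(\sqrt{-15})$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Rao's theorem, in the form given by Hartshorne \cite[2.4]{H2}, identifies the
biliaison classes of codimension two subschemes with pseudo-isomorphism classes
of coherent sheaves, up to twist. Within a class one can lower the rank of a
sheaf by dividing by a general section \cite[1.8]{H2}, but on $\PP^4$ this
usually destroys local freeness before rank two is reached. By Serre's
construction, the classes that do contain a rank two bundle are those of the
nonsingular subcanonical surfaces. Very few of them are known.

The first thing to ask is which Chern classes occur. On the complex projective
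plane every topological rank two bundle is algebraic, by Schwarzenberger
\cite{S}. The same holds on $\PP^3$, by Horrocks \cite{Ho2} and Atiyah and Rees
\cite{AR}. The case of $\PP^4$ is a long-standing problem; see \cite{H1},
\cite{OSS}. In characteristic $p$ there are examples due to Tango \cite{T},
Mohan Kumar \cite{K}, and Mohan Kumar, Peterson and Rao \cite{KPR}. In
characteristic zero, the only indecomposable rank two bundles on $\PP^4$ that we
know of in the literature are derived from the bundle of Horrocks and Mumford
\cite{HM}. The discriminant $\Delta=c_1^2-4c_2$ is unchanged by twisting, and is
multiplied by a square under finite pullback. So its class modulo squares is a
natural measure of what has been constructed. This class is $1$ for split
bundles with $\Delta\ne0$, and $-15$ for the Horrocks--Mumford bundle.

We will show that every negative class occurs.

\head{Theorem.} {\em Let $k$ be an algebraically closed field of characteristic
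$\neq2$, and let $c_1,c_2$ be integers with $c_1^2<4c_2$. Then for some $m>0$
there is a stable rank two vector bundle on $\PP^4_k$ with Chern classes
$(mc_1,m^2c_2)$.}

\bigskip
This is $(4.1)$ below. In negative discriminant, therefore, no obstruction to
algebraicity on $\PP^4$ survives finite pullback $(4.2)$. We also obtain
infinitely many positive classes, but not all of them $(4.4)$. The question
whether one can take $m=1$ whenever topology allows it is left open.

Our bundles are subsheaves of a split bundle, defined by congruences along $n$
hypersurfaces. In Section~1 we construct a sheaf whose restriction to the union
of the hypersurfaces is a sum of two twists of one line bundle of order two. It
can therefore be modified along the hypersurfaces in a $\PP^1$ of directions.
In Section~2 we show that all of these modifications are locally free where
three hypersurfaces meet, and all but possibly one where more of them meet. In
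Section~3 we let the direction vary over $\PP^4$, using a $2\times2$ matrix
whose determinant is the equation of the hypersurfaces. This gives a
two-parameter family of discriminants, and in Section~4 Pell's equation does the
rest.

The idea of describing such bundles by rank one conditions along a normal
crossing divisor comes from the work of Sasakura, Enta and Kagesawa \cite{SEK}
and of Altmann, Hochenegger and Witt \cite{AHW} on the Horrocks--Mumford bundle.
The role of a sheaf of order two is reminiscent of Barth's Kummer surfaces
\cite{B}. The freeness criterion $(2.3)$ is a known one, going back to Horrocks
\cite{Ho1}; see also \cite{Ko}. The matrix of Section~3 is a form of Cohn's
matrix \cite{C} and of Tango's map from $\PP^3$ to the Grassmannian of lines
\cite{T}, with squares replaced by higher powers.

\section{Frames along a normal crossing divisor}

\head{Hypotheses 1.1.} Throughout, $k$ is algebraically closed of characteristic
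$\ne2$. Fix $n\ge3$ and distinct elements $a_1,\dots,a_n\in k$. For a subset
$I\subseteq\{1,\dots,n\}$, let $W_I$ be the affine space with coordinates $x_i$
$(i\in I)$ and $y_j$ $(j\notin I)$. For $i\in I$ we put $y_i=1/x_i$, and we let
$D_i$ be the divisor $x_i=0$. Let
\[
F=\prod_{i\in I}x_i,\qquad F_i=F/x_i,
\]
and let $U_I\subseteq W_I$ be the open set where at most two of the $x_i$
vanish. For $i\in I$ define the rational function
\[
\theta_i=\sum_{j\ne i}(a_i-a_j)y_j+
x_i\Big(a_i\big(\sum_{j\ne i}y_j\big)^2-\sum_{j\ne i}a_jy_j^2\Big),
\]
where $j$ runs over all of $\{1,\dots,n\}-\{i\}$. Congruences of rational
functions modulo powers of $x_i$ are taken in the local ring of the generic point
of $D_i$.

The main case is $I=\{1,\dots,n\}$, and then we write $W$ and $U$. The other
cases are needed only in the proof of $(2.2)$.

\head{Definition 1.2.} A {\em frame} on an open set $V\subseteq U_I$ is a pair
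$(e_1,e_2)=(v,Fw)$, where $v=(f,g)$ and $w$ form a basis of $\OO_V^2$, and for
every $D_i$ meeting $V$ we have
\begin{itemize}
\item[1)] $f\equiv\theta_i\,g \pmod{x_i^2}$,
\item[2)] $F_i^2\det(v,w)\equiv g^2\pmod{x_i}$.
\end{itemize}

\head{Lemma 1.3.} a) {\em Every point of $U_I$ has a neighborhood with a frame.}

b) {\em If $(v,Fw)$ and $(v',Fw')$ are frames on $V$, then
\[
v'=pv+qw,\qquad w'=p'v+q'w
\]
with $q\in F^2\OO_V$ and $q'-p\in F\OO_V$. Hence the two frames differ by a matrix
in $GL_2(\OO_V)$ that is congruent to the scalar $p$ modulo $F$.}

c) {\em For any frame, $\gamma_i=(g/F_i)|_{D_i}$ is a unit on $D_i\cap V$, and
$\gamma_i=-\gamma_j$ on $D_i\cap D_j\cap V$. In the situation of {\em b)},
$\gamma_i'=p\gamma_i$.}

\pf We start with b). Condition 1) gives $\det(v,v')\equiv0$ modulo each
$x_i^2$, so $F^2$ divides $q$. Thus $p$ is a unit along $D_i$, and $g'\equiv pg$
modulo $x_i$. Condition 2) now gives $pq'\equiv p^2$, so $q'\equiv p$ modulo each
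$x_i$. Finally,
\[
e_1'=pe_1+(q/F)e_2,\qquad e_2'=Fp'e_1+q'e_2 .
\]

It remains to find near each point one frame for which c) holds. Off the
divisors, any basis will do. Near a point of just one divisor $D_i$, take
$v=(\theta_i,1)$ and $w=(-F_i^{-2},0)$.

Now consider a point of $D_i\cap D_j$. The functions
\[
\sigma=\sum_{l\ne i,j}y_l,\qquad \sigma'=\sum_{l\ne i,j}a_ly_l
\]
are regular there. Put $c=a_i-a_j$ and $h=c+(a_i\sigma-\sigma')x_j$, so that $h$
is a unit at the point. For some regular function $r$ we have
\[
\theta_i=\frac{h}{x_j}+x_i\,\frac{c+2a_i\sigma x_j+rx_j^2}{x_j^2}.
\]
Therefore $1/\theta_i$ is congruent modulo $x_i^2$ to the regular function
\[
\tau_i=\frac{x_j}{h}-x_i\,\frac{c+2a_i\sigma x_j+rx_j^2}{h^2}.
\]
Expanding $h^{-2}$, we find
\[
\tau_i\equiv\frac{x_j-x_i}{c}-\frac{2\sigma'}{c^2}\,x_ix_j
\pmod{(x_i^2,x_j^2)}.
\]
Interchanging $i$ and $j$ replaces $c$ by $-c$, and leaves the right side
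unchanged. So there is a regular function $\tau$ with $\tau\equiv\tau_i$ modulo
$x_i^2$ and $\tau\equiv\tau_j$ modulo $x_j^2$. Then $v=(1,\tau)$ satisfies 1).

Let $F_{ij}$ be the unit $F/(x_ix_j)$. Then $\gamma_i=1/(hF_{ij})$, which is a
unit on $D_i$. On $D_i\cap D_j$ we get $\gamma_i=1/(cF_{ij})=-\gamma_j$. Hence
there is a unit $\rho$ restricting to $\gamma_i^2$ on $D_i$ and to $\gamma_j^2$
on $D_j$, and $w=(0,\rho)$ satisfies 2).

\head{Lemma 1.4.} {\em Let $t\in k^*$ act on $W_I$ by $x_i\mapsto tx_i$,
$y_j\mapsto t^{-1}y_j$. For a function $h$ put $h^t(P)=h(tP)$, and put
$T(f,g)=(tf^t,g^t)$. If $(e_1,e_2)=(v,Fw)$ is a frame on $tV$, then $v'=Tv$ and
$w'=t^{2|I|-3}Tw$ define a frame on $V$, for which}
\[
e_1'=Te_1,\qquad e_2'=t^{|I|-3}Te_2,\qquad \gamma_i'=t^{|I|-1}\gamma_i^t .
\]

\pf This follows from $\theta_i^t=t^{-1}\theta_i$, $F_i^t=t^{|I|-1}F_i$ and
$\det(Tv,Tw)=t\det(v,w)^t$.

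\head{Definition 1.5.} Let $R$ be a polynomial ring over $k$ with its usual
grading. Suppose given forms $x_1,\dots,x_n\in R$ of degree $d>0$, any
$\min(n,4)$ of which are a regular sequence. They define a map
$\varphi:\mbox{Spec }R\to W$. Let $\Omega=\varphi^{-1}(U)$, and let $X$ be the
corresponding open subset of $\mbox{Proj }R$. The complement of $\Omega$ has
codimension $3$. We keep the names $F$ and $D_i$ for the pullbacks, and we let $S$
be the subscheme $F=0$. By a frame on an open subset of $\Omega$ we mean the
pullback of a frame.

Let $\G\subseteq\OO_\Omega^2$ be the subsheaf generated locally by a frame
$e_1,e_2$. By $(1.3)$ it is well defined and locally free. Let $\N$ be the sheaf
on $S$ of families $(\ell_i)$, $\ell_i\in\OO_{D_i}$, with $\ell_i=-\ell_j$ on the
scheme $D_i\cap D_j$. The same description with a plus sign gives $\OO_S$. So
$\N$ is invertible, $\N^{\otimes2}\cong\OO_S$, and each frame gives a local
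generator $\gamma=(\gamma_i)$ of $\N$.

Let $k^*$ act on $\OO_\Omega^2$ by $(f,g)\mapsto(t^df^t,g^t)$. Invariant
subsheaves of $\OO_\Omega^2$ correspond to subsheaves of $\OO_X(-d)\oplus\OO_X$,
and we use the same letter for both. A pair of forms $(f,g)$ has {\em degree} $j$
if $\deg f=j-d$ and $\deg g=j$. By $(1.4)$, applied to $t^d$, the sheaf $\G$ is
invariant.

\head{Lemma 1.6.} {\em In the situation of $(1.5)$ we have on $X$}

a) $(\OO(-d)\oplus\OO)/\G\cong\N((n-2)d)$.

b) {\em $\G/F\G\cong\N(-(n-1)d)\oplus\N(-2d)$, the two summands being generated
locally by $e_1$ and $e_2$.}

c) {\em A pair of forms of degree $j<(2n-3)d$ that is a section of $\G$ is
divisible by $F$.}

\pf The maps are $pv+qw\mapsto q\gamma$ in a), and
$pe_1+qe_2\mapsto(p\gamma,q\gamma)$ in b). They are independent of the frame by
$(1.3)$. By $(1.4)$, the operator $T$ multiplies these three coordinates by
$t^{-(n-2)d}$, $t^{(n-1)d}$ and $t^{2d}$ respectively, in addition to the
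substitution $h\mapsto h^t$. This gives the twists.

For c), we first show that $\N$ has no nonzero section $(\ell_i)$ of degree
$<(n-2)d$. The rings $R/(x_i)$ and $R/(x_i,x_j)$ are Cohen--Macaulay, and the
complement of $\Omega$ has codimension $2$ in the first and $1$ in the second. So
$\ell_i\in R/(x_i)$, and $\ell_i=-\ell_j$ in $R/(x_i,x_j)$. For distinct $i,j,l$
we get $\ell_i=-\ell_j=\ell_l=-\ell_i$ in $R/(x_i,x_j,x_l)$, so $\ell_i$ is zero
there. Thus in $R/(x_i,x_j)$ the element $\ell_i$ is divisible by each of the
other $n-2$ forms $x_l$. Any two of these are a regular sequence in that ring, so
$\ell_i$ is divisible by their product, and is zero by degree. Hence in $R/(x_i)$
it is divisible by every $x_j$ with $j\neq i$, and for the same reason it is
zero.

Now write the given section locally as $pe_1+qe_2$. Then $p\gamma$ is a section
of $\N$ of degree $j-(n-1)d<(n-2)d$. So $F$ divides $p$, and it also divides
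$e_2=Fw$.

\head{Remark 1.7.} Tensoring a coherent sheaf on a projective curve with a line
bundle of finite order does not change its Hilbert polynomial. On $\PP^2$ the
Hilbert polynomial of a sheaf determines its Chern classes. So in computing Chern
classes on a plane we may replace $\N$ by $\OO_S$.

\section{Local freeness}

\head{Definition 2.1.} Let $(\lambda_0:\lambda_1)$ be coordinates on $\PP^1$. On
$U_I\times\PP^1$ consider the subsheaf of $\OO^2$ generated locally by
\[
\lambda_0e_1+\lambda_1e_2,\qquad Fe_1,\qquad Fe_2 .
\]
It does not depend on the frame, by $(1.3)$b. It is locally free of rank two, and
its inclusion in $\OO^2$ has determinant $F^2$ up to a unit. Let $\HH_I$ be its
reflexive extension to $W_I\times\PP^1$. For $I=\{1,\dots,n\}$ we write $\HH$.

\head{Proposition 2.2.} {\em The sheaf $\HH$ is locally free at a point
$(P,\lambda)\in W\times\PP^1$ if at most three of the $x_i$ vanish at $P$, or if
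$\lambda_1\ne0$.}

\bigskip
We need two lemmas. The first is the criterion mentioned in the introduction,
whose proof we include for convenience.

\head{Lemma 2.3.} {\em Let $Y$ be a nonsingular closed subvariety of a nonsingular
variety $Z$, and let $\Sigma\subseteq Z$ be a closed set meeting $Y$ in
codimension $\ge3$ in $Y$. Let $\F$ be a reflexive sheaf on $Z$, locally free off
$\Sigma$. If $\F|_{Y-\Sigma}$ extends to a vector bundle on $Y$, then $\F$ is
locally free at every point of $Y$.}

\pf The question is local, and is trivial if $Y=Z$. Otherwise choose a nonsingular
hypersurface $Y'\supseteq Y$. By induction on the codimension, the double dual of
$\F|_{Y'}$ is locally free near $Y$. Also $\Sigma\cap Y'$ has codimension $\ge3$
in $Y'$ near $Y$. So we may assume that $Y$ is a hypersurface $t=0$.

Suppose the locus where $\F$ is not locally free meets $Y$, and localize at a
generic point of the intersection. We get a reflexive module $M$ over a regular
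local ring $(A,{\mathfrak m})$ of dimension $e\ge4$. On the punctured spectrum of
$A/t$, the module $M/tM$ is locally free, and hence agrees with a free module $L$.
Thus $H^2_{\mathfrak m}(M/tM)=H^2_{\mathfrak m}(L)=0$, and $t$ acts surjectively
on $H^2_{\mathfrak m}(M)$.

Since $M$ is reflexive, its projective dimension at every nonmaximal prime is at
most $e-3$. So $\mbox{Ext}^{e-2}(M,A)$ has finite length, and by local duality so
does $H^2_{\mathfrak m}(M)$. By Nakayama's lemma, $H^2_{\mathfrak m}(M)=0$. Then
$M/tM$ has depth $\ge2$, so it is isomorphic to $L$. Hence $M$ is free, a
contradiction.

\head{Lemma 2.4.} {\em If $n=3$, then for every $\lambda\in\PP^1$ the restriction
of $\HH$ to $U\times\{\lambda\}={\mathbb A}^3-\{0\}$ is a trivial bundle.}

\pf For $\lambda=(0:1)$ it is $F\OO^2$. Suppose $\lambda=(1:\lambda_1)$. We use
$(1.5)$ with $R=k[x_1,x_2,x_3]$ and $d=1$. As $n=3$, the restriction is invariant
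by $(1.4)$, so it comes from a bundle $\F\subseteq\G\subseteq\OO(-1)\oplus\OO$ on
$\PP^2$.

By $(1.6)$, the quotient of $\OO(-1)\oplus\OO$ by $\G$ is $\N(1)$, and the
quotient of $\G$ by $\F$ is $\N(-2)$. Since $S$ is a cubic, $(1.7)$ gives
\[
c(\F)=\frac{(1-h)(1-5h)}{1+h}=1-7h+12h^2 .
\]
These are the Chern classes of $\OO(-3)\oplus\OO(-4)$. In particular
$\chi(\F(3))=1$ and $c_2(\F(3))=0$.

By $(1.6)$c we have $H^0(\F(2))=0$. By duality $h^2(\F(3))=h^0(\F(1))=0$, so
$\F(3)$ has a nonzero section. It does not vanish on a curve, because
$H^0(\F(2))=0$. Therefore it does not vanish at all, because $c_2(\F(3))=0$. So
$\F$ is an extension of line bundles on $\PP^2$, and it splits.

\bigskip\noindent
{\em Proof of $(2.2)$.} Let $I$ be the set of $i$ with $x_i(P)=0$. We may assume
$|I|\ge3$. Let $h=\prod_{j\notin I}x_j$. Setting $y_j=1/x_j$ identifies the open
set $h\ne0$ of $W$ with an open subset of $W_I$. If $(v,w)$ satisfies $(1.2)$ for
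$W$, then $(v,h^2w)$ satisfies it for $W_I$. So a frame $(e_1,e_2)$ for $W$ gives
the frame $(e_1,he_2)$ for $W_I$, and $\HH$ is identified with $\HH_I$ after
dividing $\lambda_1$ by $h$. It is therefore enough to show that $\HH_I$ is locally
free at each point $(x,y,\lambda)$ with $x=0$, provided that $\lambda_1\ne0$ in
case $|I|\ge4$.

In the notation of $(1.4)$,
\[
T(\lambda_0e_1+t^{|I|-3}\lambda_1e_2)=\lambda_0e_1'+\lambda_1e_2' .
\]
Hence the closed set where $\HH_I$ fails to be locally free is invariant under
\[
(x,\,y,\,(\lambda_0:\lambda_1))\longmapsto
(tx,\,t^{-1}y,\,(\lambda_0:t^{|I|-3}\lambda_1)).
\]
Letting $t$ tend to $\infty$, we reduce to the point $(0,0,\lambda')$, where
$\lambda'=\lambda$ if $|I|=3$, and $\lambda'=(0:1)$ if $|I|\ge4$.

Apply $(2.3)$ with $Y=\{y=0\}\times\{\lambda'\}$, and with $\Sigma$ the complement
of $U_I\times\PP^1$. The restriction of $\HH_I$ to $Y-\Sigma$ injects into
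$\OO^2$, since $F$ is not identically zero on $Y$. If $\lambda'=(0:1)$, it is
$F\OO^2$, which is trivial. If $|I|=3$, then setting $y=0$ turns the $\theta_i$
into the functions of $(1.1)$ for the three numbers $a_i$, $i\in I$, and it turns
frames into frames. So the restriction is trivial by $(2.4)$. In both cases
$\HH_I$ is locally free along $Y$.

\section{Bundles on $\PP^4$}

\head{Theorem 3.1.} {\em Let $n\ge3$ be an integer and $\nu$ a rational number
with $-3<\nu<3$. Write $(3-\nu)/(2n)=l/K$ with positive integers $l,K$. Let $d$ be
a positive integer such that $K$ divides $d$ and $K^2$ divides $nld$.}

a) {\em There is a rank two vector bundle $\E$ on $\PP^4$ with}
\[
c_1(\E)=-(2n+1)d,\qquad \Delta(\E)=d^2\big(\nu^2-4(n-1)(n-2)\big).
\]

b) {\em If $n\ge4$, it can be taken to be stable.}

\pf Note that $0<l<K$. Put
\[
A=\frac{(3+\nu)d}{2},\qquad B=\frac{(3-\nu)d}{2}=\frac{nld}{K}.
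\]
These are positive integers divisible by $K$, and $A+B=3d$.

\head{Step 1.} {\em The construction.} In $R=k[z_0,\dots,z_4]$ choose general
forms $\xi_1,\dots,\xi_n,\alpha,\omega$ of degrees
\[
\deg\xi_i=\frac dK,\qquad \deg\alpha=\frac AK,\qquad
\deg\omega=\frac{B+(n-3)d}{K}.
\]
All we need is that no five of these $n+2$ forms have a common zero in $\PP^4$.
We apply $(1.5)$ to $x_i=\xi_i^K$. Then $F=\mu^K$, where $\mu=\xi_1\cdots\xi_n$.

The forms $\alpha\omega$ and $\mu$ both have degree $nd/K$, and
$(\alpha\omega)^K-\mu^K$ is a product of $K$ factors $\alpha\omega-\zeta\mu$ with
$\zeta^K=1$. Let $\beta$ be the product of $l$ of these factors, and $\beta'$ the
product of the others. Then
\[
M=\begin{pmatrix}\alpha^K&\beta\\ \beta'&\omega^K\end{pmatrix}
\quad\mbox{has entries of degrees}\quad
\begin{pmatrix}A&B\\ A+(n-3)d&B+(n-3)d\end{pmatrix},
\]
and $\det M=F$. On $\Omega$, let $\E\subseteq\G$ be generated locally by
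\[
s_1=\alpha^Ke_1+\beta'e_2,\qquad s_2=\beta e_1+\omega^Ke_2 .
\]
Since $\det M=F$, these generate a sheaf containing $F\G$. Its image in $\G/F\G$
does not depend on the frame, by $(1.3)$b. So $\E$ is well defined and locally
free on $\Omega$.

By $(1.4)$, the action of $t$ takes $s_1$ and $s_2$ to $t^As_1'$ and $t^Bs_2'$,
where $s_1',s_2'$ are formed from the frame $(e_1',e_2')$. So $\E$ is invariant,
and descends to $X$. We also write $\E$ for its reflexive extensions to
$\mbox{Spec }R$ and to $\PP^4$.

\head{Step 2.} {\em $\E$ is locally free on $\PP^4$.} Let $P\ne0$ be a closed point
of $\mbox{Spec }R$ outside $\Omega$, so that at least three of the $\xi_i$ vanish
at $P$.

Suppose $\omega(P)\ne0$. We have $\omega^Ks_1-\beta's_2=Fe_1$. So on the part of
$\Omega$ near $P$, the sheaf $\E$ is generated by $s_2,Fe_1,Fe_2$. It therefore
agrees there with the pullback of $\HH$ by the map
\[
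\psi=(\varphi,(\beta:\omega^K))
\]
from a neighborhood of $P$ to $W\times\PP^1$. At $\psi(P)$ we have
$\lambda_1\ne0$, so $\HH$ is locally free there by $(2.2)$.

Suppose $\omega(P)=0$. Then exactly three of the $\xi_i$ vanish at $P$, and
$\alpha(P)\ne0$. We have $\alpha^Ks_2-\beta s_1=Fe_2$, so the same argument applies
with $\psi=(\varphi,(\alpha^K:\beta'))$. This time $\HH$ is locally free at
$\psi(P)$ by the first case of $(2.2)$.

In either case $\psi^*\HH$ is a vector bundle near $P$ that agrees with the
reflexive sheaf $\E$ off a set of codimension $3$. So the two are isomorphic.

\head{Step 3.} {\em The Chern classes.} The complement of $X$ in $\PP^4$ is a
curve, so a general plane lies in $X$. The inclusions
$\E\subseteq\G\subseteq\OO(-d)\oplus\OO$ remain injective on such a plane. By
$(1.6)$, the second has cokernel $\N((n-2)d)$. The first has as cokernel the tensor
product of $\N$ with the cokernel of
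\[
M:\OO(-(n-1)d-A)\oplus\OO(-(n-1)d-B)\longrightarrow\OO(-(n-1)d)\oplus\OO(-2d).
\]
Since $S$ has degree $nd$, we obtain from $(1.7)$, modulo $h^3$,
\[
c(\E)=\frac{(1-dh)\,\big(1-((n-1)d+A)h\big)\,\big(1-((n-1)d+B)h\big)}
{\big(1+(n-2)dh\big)\,\big(1-(n-1)dh\big)} .
\]
Thus $c_1=-(2n+1)d$. The numbers $(n-1)d+A$ and $(n-1)d+B$ are
$(2n+1\pm\nu)d/2$, so
\[
c_1^2-2c_2=d^2\Big(1+\frac{(2n+1)^2+\nu^2}{2}-(n-2)^2-(n-1)^2\Big).
\]
Hence $\Delta=2(c_1^2-2c_2)-c_1^2=d^2(\nu^2-4(n-1)(n-2))$. This proves a).

\head{Step 4.} {\em Stability.} Let $n\ge4$. We must show that $H^0(\E(j))=0$ for
$j\le(2n+1)d/2$. A section of $\E(j)$ is a pair of forms $(f,g)$ of degree $j$. It
is a section of $\G$, and $j<(2n-3)d$. So by $(1.6)$c we can write
$(f,g)=F\cdot(f',g')$.

Now $F\OO^2$ is generated by $Fe_1$ and $e_2$. So the class of $(f,g)$ in
$\G/F\G$ is locally of the form $qe_2$. Since it is a combination of $s_1$ and
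$s_2$, and since $(-\beta',\alpha^K)M=(0,F)$, we have $\alpha^Kq=0$ on $S$. But
$\alpha$ is not a zero divisor on $S$, so $q=0$. Thus $(f,g)$ is a section of
$F\G$, and $(f',g')$ is a section of $\G$. Its degree is $j-nd\le d/2$. By
$(1.6)$c again it is divisible by $F$, and so it is zero.

\head{Example 3.2.} Take $n=4$, $\nu=-1$, $l/K=1/2$, and $d=2$. Then the $\xi_i$
and $\alpha$ are the five coordinates, and $\omega$ is a cubic. We get
$\Delta=-92$, and after twisting, a stable bundle with $c_1=0$, $c_2=23$.

\section{Which Chern classes occur}

\head{Theorem 4.1.} {\em Let $c_1,c_2$ be integers with $c_1^2<4c_2$. Then for some
$m>0$ there is a stable rank two vector bundle on $\PP^4$ with Chern classes
$(mc_1,m^2c_2)$.}

\pf Let $D=4c_2-c_1^2$. We first find $n\ge4$ and rational numbers $\nu$ and $r>0$
with $|\nu|<3$ and
\[
4(n-1)(n-2)-\nu^2=Dr^2 .
\]
If $D$ is not a square, Pell's equation $p^2-4Dq^2=1$ has a solution in positive
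integers with $p\ge5$. Here $p$ is odd, say $p=2n-3$. Then
$4(n-1)(n-2)=p^2-1$, and we take $\nu=0$, $r=2q$. If $D$ is a square, we take $n=6$
and $\nu=8/5$, since $80-(8/5)^2=(44/5)^2$.

Apply $(3.1)$, with $d$ so divisible that both $d$ and $m=rd$ are even integers. We
get a stable bundle $\E$ with $c_1(\E)$ even and $\Delta(\E)=-m^2D$. Some twist of
$\E$ has first Chern class $mc_1$, and its second Chern class is then $m^2c_2$.

\head{Corollary 4.2.} {\em Let $V$ be a topological complex vector bundle of rank
two on $\PP^4({\mathbb C})$ with $c_1^2<4c_2$. Let $f_m$ be the map raising the
homogeneous coordinates to the $m$-th power. Then $f_m^*V$ has an algebraic
structure for some $m>0$.}

\pf By $(4.1)$, some $f_m^*V$ has the Chern classes of an algebraic bundle $\E$.
The map $(c_1,c_2):BU(2)\to K({\mathbb Z},2)\times K({\mathbb Z},4)$ has
$4$-connected homotopy fiber. So the only obstructions to a topological
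isomorphism $f_m^*V\cong\E$ lie in $H^i(\PP^4,\pi_i BU(2))$ for $i=6,8$. These
homotopy groups are $\pi_5S^3={\mathbb Z}/2$ and $\pi_7S^3={\mathbb Z}/2$, and
$f_2^*$ is zero on mod $2$ cohomology of positive degree. Pulling back twice by
$f_2$ kills the two obstructions in turn. Hence $f_{4m}^*V\cong f_4^*\E$.

\head{Corollary 4.3.} {\em Let $k={\mathbb C}$, and let $L$ be an imaginary
quadratic field.}

a) {\em There is a stable rank two bundle on $\PP^4$ whose Chern roots generate
$L$.}

b) {\em There is a nonsingular surface $Y\subseteq\PP^4$ with
$\omega_Y\cong\OO_Y(e)$ for some $e$, such that
$L={\mathbb Q}\big(\sqrt{(e+5)^2-4\deg Y}\big)$. In particular, $Y$ is not a
complete intersection.}

\pf If $L={\mathbb Q}(\sqrt{-D})$, apply $(4.1)$ to $(c_1,c_2)=(0,D)$. This gives
a). For b), take the zero scheme $Y$ of a general section of a high twist $\E(j)$
of this bundle. It has $e+5=c_1(\E(j))$ and $\deg Y=c_2(\E(j))$. For a complete
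intersection of type $(a,b)$, the number under the radical would be $(a-b)^2$.

\head{Remark 4.4.} For positive discriminant we have only a partial result. If
$\Delta$ is a square, split bundles realize the Chern classes. Otherwise our only
source is the case $n=3$ of $(3.1)$, where $\Delta(\E)=d^2(\nu^2-8)$.

Suppose $D=c_1^2-4c_2>0$ is not a square, and is a norm from ${\mathbb Q}(\sqrt2)$.
Then the conic $\nu^2-8=Dr^2$ has a rational point, so its rational points are
dense in its real points. One of them has $\sqrt8<\nu<3$. As in $(4.1)$ we obtain
a bundle with Chern classes $(mc_1,m^2c_2)$. It is indecomposable, because $D$ is
not a square. In characteristic zero it is not semistable, because $D>0$
\cite{OSS}. So the splitting of unstable rank two bundles on $\PP^4$ proposed by
Grauert and Schneider \cite{GS} fails for these bundles.

We do not know whether the remaining positive classes, such as $D=3$ or $D=5$
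modulo squares, occur in characteristic zero.

\end{document}
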